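\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{property}{Property}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]

\title{On the Integrability of Curvature along Ricci Flow}
\author{Claude}
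\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\{(M^n,g(t)),\ 0\le t<T<\infty\}$ be a closed Ricci flow. In every dimension, and with no assumption on the curvature, we prove that $|Rm|^2-R^2$ and $\nabla^2Rm$ are integrable over $M\times[0,T)$. In particular, the curvature tensor is square integrable in space-time exactly when the scalar curvature is. The estimate has a local form whose constant depends only on the dimension and the entropy, and in this form its exponents are optimal.
\end{abstract}

\section{How much of the curvature does scalar curvature control?}

Hamilton \cite{Ha1} showed that a closed Ricci flow can stop at a finite time $T$ only if its curvature tensor becomes unbounded, and Sesum \cite{Se} showed the same for the Ricci tensor. B.~Wang \cite{W} found two integral criteria. The flow extends if $Rm\in L^{\frac{n+2}{2}}(M\times[0,T))$. It also extends if the scalar curvature $R$ lies in this space and $Ric$ is bounded below. He asked whether the lower bound is needed. Behind this question lies the expectation that, along Ricci flow, scalar curvature controls the whole curvature tensor.

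A bound on $R$ does extend K\"ahler flows \cite{Z} and Type I flows \cite{EMT,LS}. According to two recent preprints, it extends every four-dimensional flow \cite{O1}, but it does not suffice in high dimensions \cite{O2}. So in general $R$ controls $Rm$ neither in $L^\infty$ nor in $L^{\frac{n+2}{2}}$, and one has to ask in which norm it does.

The natural candidate is $L^2$. Below this exponent nothing needs to be controlled, because Bamler's theory \cite{B2} gives $Rm\in L^{2-\ep}(M\times[0,T))$ for every flow; see \cite[Theorem 1.14]{FL1}. At the exponent $2$, characteristic classes relate the integrals of $|Rm|^2$, $|Ric|^2$ and $R^2$ on four-manifolds and on K\"ahler manifolds. In dimension four this was used by Simon \cite{Si} and Bamler--Zhang \cite{BZ}, and Fang--Li \cite{FL2} have since obtained sharp estimates for the singular set there. No such formula is available in general. For noncollapsed Einstein manifolds the $L^2$ bound is a theorem of Jiang--Naber \cite{JN}, which Huang--Zhang \cite{HZ} extended to flows with bounded scalar curvature in dimensions $n\le7$.

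We show that scalar curvature always controls the curvature tensor in $L^2$, with constant one. Put
\[
 \cE\triangleq\big||Rm|^2-R^2\big|+\big|2|Ric|^2-R^2\big|+|\nabla Rm|^{4/3}+|\nabla^2Rm|,
\]
where $|Rm|^2=R_{ijkl}R_{ijkl}$.

\begin{theorem}\label{thm:global}
Every closed Ricci flow $\{(M^n,g(t)),\ 0\le t<T<\infty\}$ satisfies
\[
 \int_0^T\!\!\int_M\cE\,d\mu\,dt<\infty .
\]
In particular, $\int_0^{t}\int_M|Rm|^2$ and $\int_0^{t}\int_MR^2$ differ by a bounded amount as $t\to T$.
\end{theorem}

This follows from a local estimate. The Nash entropy $\cN$ and the space-time balls $B(p,s)$ are recalled in Definition \ref{def:basic}.

\begin{theorem}\label{thm:local}
For $n\ge3$ and $Y<\infty$ there are $s_0>0$ and $C<\infty$ with the following property. If $\{(M^n,g(t)),\ -4\le t\le0\}$ is a closed Ricci flow with $\cN\ge-Y$, then
\[
 \int_{B(p,s)}\cE\,d\mu\,dt\le Cs^{n-2}\qquad\text{for all }p\in M\times[-1,0],\ \ 0<s\le s_0 .
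\]
\end{theorem}

By Example \ref{ex}, $|Rm|^2$ and $R^2$ need not be integrable separately, and no higher power of $\cE$ obeys a uniform bound.

\begin{remark}
As far as we know, these theorems are new even for $n=3,4$. The bound on $\nabla^2Rm$ is a counterpart of the $L^1$ Hessian estimate of Naber--Valtorta \cite{NV} for Yang--Mills connections. Both theorems are a priori estimates and give no new criterion for smooth extension.
\end{remark}

If $r$ is the curvature radius, then $\cE\le Cr^{-4}$. The integral of $r^{-4}$ can diverge in two kinds of necks, modelled on $S^2\times\R^{n-2}$ and on $\R^{n-4}\times\R^4/\Gamma$. On both models $\cE$ vanishes, so the problem is to sum the \emph{first} power of the deviation from the model over all scales. We do this by contradiction. If the sum were not controlled by the boundary of the neck, then a signed average of the deviation over all base points would converge to a nonzero solution of the linearized equations, and a Liouville theorem excludes such a solution. The size of the boundary is then controlled by an almost conserved flux.

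The use of necks and the induction on entropy come from \cite{JN,CJN,NV}. For Ricci flow, cylindrical necks in all dimensions and flat necks in dimension four are studied in \cite{FL2}. The averaging and flux arguments take the place of the splitting maps, superconvexity estimates and \L ojasiewicz inequalities of those papers. We rely throughout on the compactness theory of \cite{B1,B2}, in the form given in \cite{FL1}.

\medskip
\noindent{\bf Organization.} Section 2 contains the notation and the results that we quote. Section 3 locates the necks. Section 4 proves the Liouville theorem, and Section 5 turns it into an $L^1$ estimate. Section 6 constructs the flux and derives a packing bound. Section 7 proves the two theorems and gives some consequences.

\section{Preliminary}

We regard $Rm$ as a symmetric operator on $\Lambda^2$, equal to the identity on the unit sphere. Let $D_t$ be the time derivative in Uhlenbeck's moving frame, and let $\Box=D_t-\Delta$. Then \cite{Ha2}
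\begin{equation}\label{eq:evol}
 \Box Rm=Q(Rm)\triangleq2(Rm^2+Rm^{\#}),\qquad \Box R=2|Ric|^2,\qquad \partial_td\mu=-R\,d\mu .
\end{equation}
For every tensor $F$, in an orthonormal frame,
\begin{equation}\label{eq:comm}
 \Box\nabla_aF=\nabla_a\Box F+2\sum_bRm(e_a,e_b)\nabla_bF ,
\end{equation}
where $Rm(e_a,e_b)=[\nabla_a,\nabla_b]$ acts on the indices of $F$.

\begin{example}\label{ex}
On the shrinking product of a round $S^2$ with a flat torus we have $\cE=0$ and $|Rm|=R=(T-t)^{-1}$. The volume is proportional to $T-t$, so $\int\!\!\int|Rm|^2=\int\!\!\int R^2=\infty$.

Next take Ricci flat Kummer metrics on $K3$ with Eguchi--Hanson bubbles of size $\sigma\to0$, multiplied by a flat torus. These static flows have uniformly bounded entropy and $R=0$. The integrals of $|Rm|^{2\alpha}$ and $|\nabla^2Rm|^\alpha$ are at least $c\sigma^{4-4\alpha}$. So for $n\ge4$ there is no uniform bound when $\alpha>1$.
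\end{example}

\begin{definition}\label{def:basic}
The letters $x,y,p,q$ denote space-time points, and $t(x)$ is the time of $x$. Let $K_x=(4\pi\tau)^{-n/2}e^{-f_x}$ be the conjugate heat kernel based at $x$, where $\tau=t(x)-t$, and let $d\nu_{x;t}=K_x\,d\mu_{g(t)}$. The Nash entropy is
\[
 \cN_x(\tau)\triangleq\int_Mf_x\,d\nu_{x;t(x)-\tau}-\frac n2 .
\]
We write $\cN\ge-Y$ if this bound holds for all $x$ and $\tau$. For a flow on $[-4,0]$ and $t(y)\le t(x)$, the space-time distance of \cite{FL1} is
\[
 d(x,y)\triangleq\inf_{-3.96\le t\le t(y)}\max\Big\{\sqrt{t(x)-t},\ d_{W_1}^{g(t)}(\nu_{x;t},\nu_{y;t})\Big\},
\]
and $B(x,s)$ is a ball for $d$. The curvature radius $r(x)$ is the largest $s\le1$ such that $|Rm|\le s^{-2}$ on the product of the $g(t(x))$-ball of radius $s$ about $x$ with $[t(x)-s^2,t(x)]$. It is continuous and positive. Finally,
\[
 dm\triangleq r^{-4}\,d\mu\,dt .
\]
\end{definition}

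Until Theorem \ref{thm:local} is proved, all flows are as in that theorem, and all base points have time at least $-3$. The constants $c,C$ depend only on $n$ and $Y$ unless we say otherwise. Statements about a scale $s$, and about the necks defined below, are made for scales at most $s_0$, where $s_0$ may depend on the parameters in the statement. Only finitely many parameter values are used in the end. Thus, when we argue by contradiction and rescale, the flows exist on longer and longer backward intervals.

\begin{theorem}[{\cite[\S\S3,5,6,9,10]{B1}, \cite[\S3 and Theorem 1.12]{FL1}}]\label{thm:basic}
\leavevmode
\begin{enumerate}
\item We have $|t(x)-t(y)|\le d(x,y)^2$, and $d\le d_{g(t)}$ on each slice. The space-time volume of $B(x,s)$ lies between $cs^{n+2}$ and $Cs^{n+2}$.
\item Some point at time $t(x)-s^2$ is within distance $Cs$ of $x$. If $s\le r(x)$, it can be taken on the world line of $x$.
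\item The function $\cN_x(\tau)\le0$ is continuous, and it is nonincreasing in $\tau$. Also $\int R\,d\nu_{x;t(x)-\tau}\le\frac n{2\tau}$.
\item The injectivity radius at $x$ is at least $c\,r(x)$, and
\begin{equation}\label{eq:lip}
 r(y)\le C_0\big(r(x)+d(x,y)\big).
\end{equation}
\item $\int_{B(x,s)}r^{-3}\,d\mu\,dt\le Cs^{n-1}$.
\end{enumerate}
\end{theorem}

Inequality \eqref{eq:lip} combines the $\ep$-regularity theorem for $\cN$, its converse, and the Lipschitz dependence of $\cN_x$ on $x$.

\begin{theorem}[{\cite[Theorems 1.3, 1.5, 1.9 and \S7]{FL1}}]\label{thm:cpt}
A sequence of pointed rescaled flows as above subconverges, for the distances $d$, to a space $Z$ with a dense open regular part $\cR$. Points whose curvature radii are bounded below converge to points of $\cR$, and on $\cR$ the flows converge smoothly. If $x_i\to x$, then $\cN_{x_i}\to\cN_x$ and $K_{x_i}\to K_x$ smoothly on $\cR\cap\{t<t(x)\}$. Each $\nu_{x;t}$, $t<t(x)$, is a probability measure on $\cR_t$.

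If $\cN_x$ is constant, then $\cR\cap\{t<t(x)\}$ has connected slices and is a gradient shrinking soliton with potential $f_x$. The soliton flow is complete there, and it realizes every parabolic rescaling of $(g,K_x)$ about $x$.
\end{theorem}

A \emph{model} $\cM$ is one of the following flows, with coordinate $z$ on the Euclidean factor and with a scale function $b$.
\begin{itemize}
\item \emph{Cylindrical:} $S^2\times\R^{n-2}$ or $\R P^2\times\R^{n-2}$, with metric $2|t|g_{S^2}+dz^2$ for $t<0$, and $b=\sqrt{|t|}$.
\item \emph{Conical:} the static flat flow $\R^{n-4}\times(\R^4\setminus0)/\Gamma$ for $t\le0$, and $b=|w|$, $w\in\R^4$. Here $\Gamma\subset O(4)$ acts freely on $S^3$, and $1<|\Gamma|\le e^Y$.
\end{itemize}
There are finitely many models. For $t<0$ each carries a standard Gaussian of mass one, centered at the origin at time $0$. Put
\[
 \cM(L)\triangleq\{L^{-1}\le b\le L,\ |z|\le L,\ t\ge-L^2\}.
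\]
An \emph{$\ep$-chart} is an embedding $\Phi$ of a part of a model into a rescaled and time-translated flow, preserving time and world lines, such that $\Phi^*g$ is $\ep$-close to the model metric in $C^{[1/\ep]}$.

\begin{definition}
A point $y$ is an \emph{$\ep$-neck point} if $y=\Phi(o)$ for an $\ep$-chart on $\cM(1/\ep)$, where $b(o)=1$, $z(o)=0$ and, in the conical case, $t(o)=0$.

A point $x$ is an \emph{$(\ep,s)$-center} if, after normalizing to $s=1$ and $t(x)=0$, there is an $\ep$-chart on $\cM(1/\ep)\cap\{t\le-\ep^2\}$ for which $K_x\circ\Phi$ is also $\ep$-close to the Gaussian.

In both cases the \emph{type}, cylindrical or conical, is that of the model.
\end{definition}

\begin{theorem}[{\cite{B2}; see also \cite[\S8]{FL1}}]\label{thm:strat}
Let $\ep,\eta\in(0,1)$. Consider the points $x\in B(p,10s)$ with $r(x)\le\eta s$ that are not $(\ep,s')$-centers for any $s'\in[\eta s,s]$. They can be covered by $C(\ep)\eta^{-(n-\frac52)}$ balls of radius $\eta s$.
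\end{theorem}

This is Bamler's quantitative stratification for the stratum of dimension $n-3$, written in our terms. His bound $C(\ep')\eta^{-(n-3)-\ep'}$ applies to the points that are not $\ep'$-close to an $(n-2)$-symmetric soliton at any of these scales. These solitons are $\R^n$ and the models. For small $\ep'$, closeness to $\R^n$ at scale $s'$ gives $r(x)>s'$, and closeness to a model makes $x$ an $(\ep,s')$-center by smooth convergence.

\section{Necks and Their Centers}

Fix a small $\ep_0=\ep_0(n,Y)$. All parameters $\ep$ below are at most $\ep_0$. The type of a neck point is then well defined. The type of a center cannot change between two scales whose ratio is at most $2$, because the two charts carry most of the mass of the same $\nu_{x;t}$.

For a neck point $y$, let
\[
 N_L(y)\triangleq\{y':\ d(y,y')<Lr(y),\ \ L^{-1}r(y)<r(y')<Lr(y)\},
\]
where we add the condition $t(y')\le t(y)$ if $y$ is conical. For a set $U$ of neck points, let $U^L\triangleq\bigcup_{y\in U}N_L(y)$.

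\begin{property}\label{pr:chart}
For every $L$ there is $L'$ such that, for small $\ep$, the chart of an $\ep$-neck point $y$ satisfies
\[
 0.9\,b\le r\circ\Phi\le1.1\,b\ \text{ on }\cM(L),\qquad\Phi(\cM(L))\subset N_{L'}(y).
\]
Moreover, $\Phi(\cM(L))$ consists of $\ep_0$-neck points of the type of $y$.
\end{property}

\begin{proof}
All claims except the upper bound for $r$ in the conical case follow from the definitions and Theorem \ref{thm:basic}. Suppose that bound fails at $\Phi(q)$. Then the curvature radius, and so the injectivity radius, is at least $c\,b(q)$ along the radial segment from $q$ toward the axis. Near the axis this segment meets very short loops whose holonomy is close to a nontrivial element of $\Gamma$. This is impossible for small $\ep$.
\end{proof}

\begin{lemma}\label{lem:center}
There is $C_1=C_1(n,Y)$ such that for all $A\ge1$ and $\ep'>0$ the following holds when $\ep$ is small. Let $x$ be an $(\ep,s)$-center and let $d(x,y)\le As$. If $x$ is conical, assume also that $t(y)\le t(x)+\ep s^2$.
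\begin{enumerate}
\item If $r(y)\ge s/A$, then $y$ is an $\ep'$-neck point of the type of $x$.
\item If $r(y)\le s$, then there is $y'$ with $d(y,y')\le C_1s$ and $s/2\le r(y')\le2s$. In the conical case one can take $t(y')=t(y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take sequences $x_i,y_i$ with $\ep_i\to0$, $s=1$, $t(x_i)=0$ and a fixed model. It suffices to verify the conclusions along a subsequence. Let $x,y\in Z$ be the limits.

The charts carry a definite mass of $\nu_{x_i}$, so they stay at bounded distance from $x_i$. They converge to an isometric embedding of $\cM\cap\{t<0\}$ into $\cR$, and its image carries the full mass of $\nu_x$. Hence $\cN_x$ is constant, and $\cR_t$ is connected for $t<0$. In fact $\cR_t=\cM_t$. In the cylindrical case this holds because $\cM_t$ is complete. In the conical case, a path in $\cR_t$ that leaves $\cM_t$ has $b\to0$ as it first does so. This would give arbitrarily short loops with a fixed nontrivial holonomy near a regular point.

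Next, $t(y)\le0$. In the conical case this is assumed. In the cylindrical case, Theorem \ref{thm:basic}(3) and Fatou's lemma give $|t|^{-1}\le\frac n2(t(y)-t)^{-1}$ for all $t<\min\{0,t(y)\}$, which excludes $t(y)>0$.

In the conical case, apply pseudolocality \cite[\S10]{Pe} at a small negative time. It bounds the curvature on the image of any compact subset of the cone up to time $t(y_i)$. So the charts extend to that time, and the metrics still converge smoothly to the flat one.

For (1), move $y_i$ backward along its world line for a small fixed time. By \eqref{eq:lip} the new points have $r\ge c/A$, so they converge to a point of $\cM$ with $b\ge c/A$. In the cylindrical case this shows that $t(y)<0$. In both cases $y_i$ lies in the image of a fixed compact part of the model. After a translation and a rescaling, the chart exhibits $y_i$ as an $\ep'$-neck point.

For (2), Theorem \ref{thm:basic}(2) and the density of $\cR$ give $q\in\cM$ with $d(y,q)\le C$ and $t(y)-2\le t(q)\le t(y)-\frac12$. By \eqref{eq:lip}, $b(q)\le C$. In the cylindrical case, follow the world line of $q$ to $t=-1$. In the conical case, move radially to $b=1$ and then follow the world line to time $t(y_i)$. The distance covered is at most a constant independent of $A$.
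\end{proof}

We call $x$ \emph{$\delta$-pinched at scale $s$} if $r(x)\le\delta s$ and $\cN_x(\delta s^2)-\cN_x(\delta^{-1}s^2)\le\delta$.

\begin{lemma}\label{lem:dich}
For all $\ep,a>0$ there are $\eta,\delta\in(0,1)$ with the following property. Let $S\subset B(p,10s)$ consist of points that are $\delta$-pinched at scale $s$. Then either every point of $S$ is an $(\ep,s)$-center, or $S$ can be covered by $a\eta^{2-n}$ balls of radius $\eta s$.
\end{lemma}

\begin{proof}
Theorem \ref{thm:cpt} has two consequences.

(a) Given $\ep'$ and $L$, let $\delta$ be small. If a point that is $\delta$-pinched at scale $s$ is an $(\ep',s')$-center for one $s'\in[s/L,Ls]$, then it is a $(2\ep',s')$-center for every such $s'$. Indeed, as $\delta\to0$ the limit has constant entropy. The charts subconverge, with the loss of one derivative, on the interior of their domains. The soliton flow moves the limit chart to any other scale, and smooth convergence transfers it back to the sequence.

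(b) If $\ep'$ is small in terms of $\ep$, and $x'$ is a $(2\ep',s')$-center, then every $x$ with $d(x,x')\le2\ep's'$ is an $(\ep/2,s')$-center. Indeed, as $\ep'\to0$ the two points have the same limit, and so do their kernels.

Fix $\ep'$ by (b). Choose $\eta$ with $C(\ep')\eta^{1/2}\le a$, and put $L=\max\{1/\eta,10/\ep'\}$. Choose $\delta\le\eta$ so that (a) holds for both $\ep'$ and $\ep/2$. If $S$ has no cover of the stated kind, then by Theorem \ref{thm:strat} some $x'\in S$ is an $(\ep',s')$-center with $s'\in[\eta s,s]$. By (a) it is a $(2\ep',Ls)$-center. By (b) every $x\in S$ is an $(\ep/2,Ls)$-center, and by (a) again it is an $(\ep,s)$-center.
\end{proof}

\section{A Liouville Theorem on the Models}

We attach to each neck a tensor $W$ that vanishes on the model and solves a linear system.

In a conical neck, let $W\triangleq Rm$, regarded as a $2$-form with values in $\Lambda^2$. Then $\Box W=Rm*W$, and $d^\nabla W=0$ by the second Bianchi identity.

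In a cylindrical neck, $Rm$ is close to the smooth cone of operators $k\,\omega\otimes\omega$, where $k>0$ and $\omega$ is the area form of a $2$-plane $V$. Nearest point projection to this cone gives
\[
 Rm=k\,\omega\otimes\omega+E,\qquad E\omega\in\Lambda^2H,\qquad H\triangleq V^\perp .
\]
The condition on $E$ says exactly that $E$ is normal to the cone. Let $\Pi$ be the orthogonal projection onto $V$, and put
\[
 W\triangleq(\cA,E,\xi)\triangleq(\nabla\Pi,E,dR).
\]
A related system for the derivative of a projection appears in Kotschwar's work \cite{Ko}. The tensor $W$ satisfies the following linear constraints:
\begin{equation}\label{eq:constr}
\begin{gathered}
 \cA_a\text{ is symmetric and interchanges }V\text{ and }H,\\
 E\text{ is an algebraic curvature operator with }E\omega\in\Lambda^2H,\\
 \nabla_a\cA_b-\nabla_b\cA_a=[E(e_a,e_b),\Pi],\qquad d\xi=0 .
\end{gathered}
\end{equation}
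Let $Q'$ be the derivative of $Q$ at $k\,\omega\otimes\omega$. Below, $*$ denotes a bilinear expression whose coefficients are smooth functions of $Rm$.

\begin{lemma}\label{lem:system}
In a cylindrical neck,
\begin{align*}
 \Box\cA_a&=2\sum_b[Rm(e_a,e_b),\cA_b]+\nabla_a(E*E+\cA*\nabla Rm),\\
 \Box E&=Q'(E)+E*E+\cA*\nabla Rm,\\
 \Box\xi&=2R\,\xi+\nabla(Rm*E).
\end{align*}
\end{lemma}

\begin{proof}
By \eqref{eq:evol}, $Q'(E)$ is $k$ times a linear combination of
\begin{equation}\label{eq:Qprime}
 \omega\otimes E\omega+E\omega\otimes\omega\qquad\text{and}\qquad\mathrm{ad}_\omega\,E\,\mathrm{ad}_\omega .
\end{equation}
So $Q'(E)\omega\in\Lambda^2H$, that is, $Q'(E)$ is again normal. Also $Q(k\,\omega\otimes\omega)$ is a multiple of $\omega\otimes\omega$.

Write $\Pi=F(Rm)$ and $E=G(Rm)$ with $F,G$ smooth and equivariant. Let $\mathcal V$ be the linear space spanned by $\omega\otimes\omega$ and the normal operators. Near $Rm$, the map $F$ is constant on $\mathcal V$, and $G$ is linear on $\mathcal V$. Since $\ker DF=\mathcal V$, the tensor $\nabla_aRm$ lies in $\mathcal V$ up to a term linear in $\cA_a$. Moreover $Q(Rm)-Q(E)\in\mathcal V$. Therefore
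\[
 \Box\Pi=DF(Q(Rm))-\sum_aD^2F(\nabla_aRm,\nabla_aRm)=E*E+\cA*\nabla Rm .
\]
The same computation with $G$ gives the second equation. The other two follow from \eqref{eq:comm} and the identity $2|Ric|^2-R^2=Rm*E$.
\end{proof}

From now on, when we pull $W$ back by a chart, we also lift it to the finite cover $S^2\times\R^{n-2}$ or $\R^{n-4}\times(\R^4\setminus0)$ of the model. We need one more linear relation, a form of the Kazdan--Warner identity \cite{KW}. Let $\Sigma$ be the sphere $\{z=0,\ t=-1\}$, and let $\mathbf n:\Sigma\to\R^3$ be its unit position vector.

\begin{lemma}\label{lem:KW}
There is a fixed bounded linear map $\mathcal L$, defined on the restrictions of $(\cA,E)$ to $\Sigma$, such that in every cylindrical $\ep$-chart
\[
 \int_\Sigma R\,\mathbf n\,dA=\mathcal L(\cA,E)+O\big(\ep\|W\|_{C^0(\Sigma)}\big).
\]
Here $dA$ is the area element of the model.
\end{lemma}

\begin{proof}
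Let $\kappa=\sqrt{k(o)}$. On $V\oplus\R$ consider the metric connection
\[
 D_u(v,h)=\big(\Pi\nabla_uv+\kappa h\,\Pi u,\ \ u(h)-\kappa\langle v,u\rangle\big).
\]
Its curvature $\mathcal F(u,u')$ equals $(k-\kappa^2)\,\Pi u\wedge\Pi u'$, plus terms linear in $\cA$ and $E$, plus $\cA*\cA$. Also $k-\kappa^2=\frac12(R-R(o))$ up to terms linear in $E$. In particular $|\mathcal F|\le C\|W\|\le C\ep$ on $\Sigma$.

Use polar coordinates $(\vartheta,\phi)$ on $\Sigma$, and trivialize the bundle by parallel transport along the meridians. The connection form is then $\alpha\,d\phi$, where $\alpha(0,\phi)=0$ and $\partial_\vartheta\alpha=\mathcal F(\partial_\vartheta,\partial_\phi)$. The loop $\vartheta=\pi$ is constant, so its holonomy is trivial. Hence
\[
 \int_\Sigma\mathcal F=\int_0^{2\pi}\alpha(\pi,\phi)\,d\phi=O(\|W\|^2).
\]
On the model, $D$ is the flat connection of $\R^3$ along the round sphere. There $\Pi u\wedge\Pi u'$ is, up to a fixed sign, $dA(u,u')$ times the infinitesimal rotation about $\mathbf n$. All coefficients in the chart are within $O(\ep)$ of those on the model, and $\int_\Sigma\mathbf n\,dA=0$. The lemma follows.
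\end{proof}

A \emph{linearized solution} is a smooth tensor $W$ on the cover of a model that satisfies the above relations with the coefficients of the model. In the conical case this means
\[
 (\partial_t-\Delta)W=0,\qquad dW=0 .
\]
In the cylindrical case it means \eqref{eq:constr} together with
\begin{equation}\label{eq:lin}
\begin{gathered}
 \Box\cA_a=2\sum_b[Rm(e_a,e_b),\cA_b],\qquad\Box E=Q'(E),\qquad\Box\xi=2R\,\xi+Rm*\nabla E,\\
 \int_\Sigma f\,\mathbf n\,dA=\mathcal L(\cA,E)\quad\text{whenever }df=\xi|_\Sigma .
\end{gathered}
\end{equation}
Let $|W|_b$ be the scale invariant norm, which is $b^2|W|$ in the conical case and $b|\cA|+b^2|E|+b^3|\xi|$ in the cylindrical case. For $s>0$ and $D\ge2\max\{1,s\}$, put
\[
 Q_{s,D}\triangleq\{s\le b\le2s,\ |z|\le D,\ t\ge-D^2\}.
\]
In both cases $\int_{Q_{s,D}}b^{-4}$ is comparable to $D^{n-2}$.

\begin{proposition}\label{prop:liouville}
If the mean values of $|W|_b$ over the sets $Q_{s,D}$ are bounded, then the linearized solution $W$ vanishes.
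\end{proposition}

\begin{proof}
\emph{Conical case.} The hypothesis reads $\int_{Q_{s,D}}|W|\le Cs^2D^{n-2}$. So $W$ is locally integrable on $\R^n\times(-\infty,0)$, and locally $\int_{b\le s}|W|=O(s^2)$. A cutoff at distance $s$ from the axis has gradient $O(s^{-1})$. Hence $dW=0$ across the axis in the sense of distributions.

Let $\mathcal T=(\partial_t-\Delta)W$. On $\{b\le2s\}$, the product of the cutoff with a coordinate $w^a$ has second derivatives $O(s^{-1})$. Hence $w^a\mathcal T=0$ for $a=1,\dots,4$. Since $d\mathcal T=0$, we obtain
\[
 dw^a\wedge\mathcal T=d(w^a\mathcal T)=0,\qquad a=1,\dots,4 .
\]
A $2$-form whose wedge products with four independent covectors vanish is zero. So $W$ solves the heat equation on all of $\R^n\times(-\infty,0)$. Its mean over a parabolic box of size $D$ is $O(D^{-2})$, and the mean value inequality gives $W=0$.

\emph{Cylindrical case.} Write $\tau=|t|=1/R$. Say that $u$ has \emph{order $\gamma$} if the mean of $|u|$ over each $Q_{s,D}$ is at most $Cs^\gamma$. Thus $\cA,E,\xi$ have orders $-1,-2,-3$. We use two facts.

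(i) \emph{A nonnegative subsolution of the heat equation of negative order vanishes.} Its average over $S^2$ is a subsolution on $\R^{n-2}$ with polynomial growth in the mean. Bound it by its Gaussian integral at an earlier time, and average that time over $[-4s^2,-s^2]$. For large $s$ the result is at most $Cs^\gamma$, which tends to $0$.

(ii) \emph{A solution $u$ of the heat equation of order $1$ vanishes.} The coefficient in $u$ of a spherical harmonic of degree $\ell$ is $\tau^{\ell(\ell+1)/2}v(z,t)$, where $v$ solves the Euclidean heat equation. If $\ell\ge1$, then $v$ has negative order and (i) applies to $|v|$. If $\ell=0$, the Gaussian representation gives $|\nabla^2v|\le C/s$ for all large $s$. So $v$ is affine and independent of time, and letting $s\to0$ gives $v=0$.

Fix a parallel vector $h\in H$, and put $J(e_a)=\cA_ah\in V$. By \eqref{eq:lin}, $\Box J=0$ on $H$. On $V$ we have
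\[
 \Box J=R\big((\tr J)\,\mathrm{Id}-J^{T}\big).
\]
By (i), the restriction $J|_H$ and the trace free symmetric part of $J|_V$ vanish. The trace and the skew part are functions $u$ with $\Box u=Ru$. Then $\tau u$ solves the heat equation and has order $1$, so they vanish by (ii). Hence $\cA=0$.

Now \eqref{eq:constr} shows that $E$ vanishes on $V\wedge H$, and the first Bianchi identity gives $E\omega=0$. So $E$ is supported on $\Lambda^2H$. By \eqref{eq:Qprime}, $\Box E=0$, and (i) gives $E=0$.

We are left with $\Box\xi=2R\xi$. The function $\tau^2\xi(h)$ solves the heat equation and has order $1$, so it vanishes. Since $\xi$ is closed, $\xi=df$ for a function $f$ that is independent of $z$ and has mean zero on $S^2$. Its component of degree $\ell$ is proportional to $\tau^{\ell(\ell+1)/2-2}$, and $f$ has order $-2$. Only $\ell=1$ can occur, and the last relation in \eqref{eq:lin} removes this component.
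\end{proof}

\section{Summing the Deviation over a Neck}

At an $\ep_0$-neck point, let $e\triangleq|W|_r$ be the scale invariant norm of $W$, formed with $r$ in place of $b$. At all other points let $e\triangleq1$. Then $e\le C$ everywhere, and $e\le C\ep$ at $\ep$-neck points.

In a chart, $W$ solves a linear system with principal part $\partial_t-\Delta$ and with smoothly bounded coefficients. For $\ep$ small in terms of $l$ and $L$, interior estimates give
\begin{equation}\label{eq:interior}
 \|W\|_{C^l(\cM(L))}\le C(l,L)\int_{\cM(2L)}|W| .
\end{equation}
By Property \ref{pr:chart}, fix $L_0$ with $\Phi(\cM(20))\subset N_{L_0}(y)$, and put
\[
 e^*(y)\triangleq r(y)^{2-n}\int_{N_{L_0}(y)}e\,dm .
\]
For small $\ep$, in the chart of an $\ep$-neck point $y$ we then have
\begin{equation}\label{eq:estar}
 \|W\|_{C^2(\cM(10))}\le Ce^*(y),\qquad\text{and so}\qquad\cE(y)\le Cr(y)^{-4}e^*(y).
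\end{equation}
For the second inequality in the cylindrical case, note that $\nabla Rm$ is linear in $\xi$, $\cA$ and $\nabla E$, while $|Rm|^2-R^2$ and $2|Ric|^2-R^2$ have the form $Rm*E$.

\begin{proposition}\label{prop:sum}
There are $L\ge L_0$ and $\ep_1>0$, depending only on $n$ and $Y$, such that every Borel set $U$ of $\ep_1$-neck points satisfies
\[
 \int_Ue^*\,dm\le C\int_{U^L\setminus U}e\,dm .
\]
\end{proposition}

\begin{proof}
All these integrals are finite, since the flow is smooth on a compact interval. By Fubini's theorem and the volume bound, $\int_Ue^*dm\le C\int_{U^{L_0}}e\,dm$. So it is enough to prove that
\begin{equation}\label{eq:contract}
 \int_Ue\,dm\le\frac14\int_{U^L}e\,dm
\end{equation}
when the points of $U$ have one type. Indeed, for general $U$ we then have \eqref{eq:contract} with the factor $\frac12$, and hence $\int_{U^L}e\,dm\le2\int_{U^L\setminus U}e\,dm$.

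Suppose that \eqref{eq:contract} fails along a sequence of flows and sets $U$ of a fixed type, with $\ep_1\to0$ and $L\to\infty$. We suppress the index of the sequence and write $I=\int_Ue\,dm$. Then $\int_{U^L}e\,dm<4I$.

Choose finitely many disjoint Borel sets $U_j\subset U$ and points $y_j\in U_j$ such that $U_j\subset B(y_j,r(y_j))$, such that $r/r(y_j)\in[\frac12,2]$ on $U_j$, and such that $\sum_jm(U_j)e(y_j)\ge I/2$. Let $\Phi_j$ be the chart of $y_j$, lifted to the cover and rotated so that one fixed point $o$ is sent to $y_j$. Let $W_j$ be the pullback of $W$, in the units of that chart.

\emph{Claim.} For fixed $s$ and $D$, far enough along the sequence,
\begin{equation}\label{eq:transport}
 \sum_jm(U_j)\int_{Q_{s,D}}|W_j|_b\,b^{-4}\le CD^{n-2}I,
\end{equation}
where $C$ does not depend on $s$ or $D$.

The $j$th integral is at most $Cr(y_j)^{2-n}\int_{\Phi_j(Q_{s,D})}e\,dm$, and $\Phi_j(Q_{s,D})\subset U^L$. So it suffices to show, for each point $y'$, that
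\begin{equation}\label{eq:count}
 \sum_{j:\ y'\in\Phi_j(Q_{s,D})}m(U_j)\,r(y_j)^{2-n}\le CD^{n-2}.
\end{equation}
The radii $r(y_j)$ in this sum agree up to a factor $4$. Let $y_k$ be a latest one among these $y_j$, and use the units of $\Phi_k$. Each $y_j$ is joined to $y'$, inside its own chart, by a piece of a world line and a spatial path of length at most $CD$. Along both pieces $r$ lies between $c\min\{1,s\}$ and $C\max\{1,s\}$. By Property \ref{pr:chart}, the same path stays in the chart $\Phi_k$, and its $z$-coordinate there changes by at most $CD$. Hence
\[
 y_j\in\Phi_k\big(\{c\le b\le C,\ |z|\le CD,\ t\ge-CD^2\}\big).
\]
This set is covered by $CD^{n-2}$ balls of radius $1$. The disjoint sets $U_j$ lie within distance $C$ of it, so the volume bound gives \eqref{eq:count}. The claim is proved.

Among the finitely many components of a tensor at $o$, there is one, say $\pi$, with $\sum_jm(U_j)|\pi(W_j)|\ge cI$. After passing to a subsequence, $\pi$ is fixed. Choose signs $\sigma_j=\pm1$ with $\sigma_j\pi(W_j)\ge0$, and set
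\[
 \overline W\triangleq\frac1I\sum_j\sigma_j\,m(U_j)\,W_j .
\]
Then $\pi(\overline W)\ge c$. By \eqref{eq:interior} and \eqref{eq:transport}, the sums $I^{-1}\sum_jm(U_j)\|W_j\|_{C^l}$ stay bounded on each compact subset of the model, for each $l$. So $\overline W$ subconverges smoothly to a nonzero tensor $W_\infty$.

Each $W_j$ satisfies the relations that define a linearized solution, up to an error $o(1)\|W_j\|_{C^2}$ on compact sets. Here $o(1)$ is uniform in $j$. In the cylindrical case this follows from Lemmas \ref{lem:system} and \ref{lem:KW}, because $E$, $\nabla Rm$ and their derivatives tend to zero. These relations are linear, so $W_\infty$ is a linearized solution. By \eqref{eq:transport}, the means of $|W_\infty|_b$ over the sets $Q_{s,D}$ are bounded. This contradicts Proposition \ref{prop:liouville}.
\end{proof}

We fix these $L$ and $\ep_1$, taking $\ep_1$ small enough for \eqref{eq:estar}.

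\section{Flux and Local Packing Control}

Each kind of neck carries a flux that is conserved up to an error linear in $e^*$. In a cylindrical neck it is $R\,d\mu$, since \eqref{eq:evol} and \eqref{eq:estar} give
\begin{equation}\label{eq:cylflux}
 \partial_t(R\,d\mu)=\big(\Delta R+2|Ric|^2-R^2\big)\,d\mu=O(r^{-4}e^*)\,d\mu .
\end{equation}
On the conical model it is the divergence free field $|w|^{-4}w$. We recover this field from the holonomy of the neck.

\begin{lemma}\label{lem:field}
Let $\ep$ be small, and let $\Omega$ be a set of conical $\ep$-neck points in one time slice. There is a smooth vector field $X$ near $\Omega$ such that, on $\Omega$,
\[
 \frac r2<|X|<2r,\qquad|\nabla X|\le C,\qquad\langle X,\nabla\log|X|\rangle\ge\frac12,\qquad\big|\Div(|X|^{-4}X)\big|\le Cr^{-4}e^* .
\]
\end{lemma}

\begin{proof}
For a loop $\gamma$ at $y$ and $v\in T_yM$, solve $\nabla_{\dot\gamma}u=\dot\gamma$ with initial value $v$, and let $h_\gamma(v)$ be the final value. The affine isometry $h_\gamma$ is the holonomy of a connection on the affine tangent bundle. The curvature of this connection is $Rm$, because $\nabla$ has no torsion.

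Cover $\Omega$ by geodesic balls of radii $c\,r(y_j)$ about points $y_j\in\Omega$, so that the doubled balls have bounded overlap and lie within the injectivity radius. Choose a partition of unity $\psi_j$ near $\Omega$, supported in the doubled balls, with $|\nabla\psi_j|\le C/r$ on $\Omega$. In the link $\{b=1,z=0\}$ of the chart of $y_j$, choose one shortest model loop at $y_j$ for each element of the fundamental group. For $y$ in the doubled ball, join these loops to $y$ by the short geodesic. Write the average of their holonomies as
\[
 P_j(v)=X_j+B_jv,\qquad v\in T_yM .
\]
On the model, $X_j=w$ and $B_j$ is the projection onto $\R^{n-4}$, because $\Gamma$ fixes no nonzero vector of $\R^4$. In the chart these identities hold up to $O(\ep)$.

Fix $y\in\Omega$ and use the units of its chart $\Phi$. We work in the slice of $y$. Let $\varkappa$ be the supremum of $|Rm|$ on $\Phi(\cM(10))$, so that $\varkappa\le C\min\{\ep,e^*(y)\}$. If the $j$th doubled ball contains $y$, then Property \ref{pr:chart} gives
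\[
 \text{link of }\Phi_j\ \subset\ \Phi(\cM(10))\ \subset\ \Phi_j(\cM(100))\ \subset\ \Phi(\cM(1000)).
\]
Each composite of two consecutive inclusions is a homotopy equivalence. So the loops belonging to $j$ represent each element of $\pi_1(\Phi(\cM(10)))$ exactly once.

Homotopic loops of bounded length in this region are joined by a homotopy of bounded area, through loops of bounded length. Their holonomies therefore differ by $O(\varkappa)$. Consequently
\[
 P_j=P_k+O(\varkappa),\qquad P_j\circ P_j=P_j+O(\varkappa)
\]
for all indices $j,k$ that occur at $y$. Moving $y$ changes the loops by conjugation and by a thin geodesic triangle. So $P_j$ is parallel for the affine connection up to $O(\varkappa)$. These statements give
\[
 X_j-X_k=O(\varkappa),\quad B_j-B_k=O(\varkappa),\quad B_jX_j=O(\varkappa),\quad B_j^2-B_j=O(\varkappa),
\]
and $\nabla X_j=\mathrm{Id}-B_j+O(\varkappa)$. The eigenvalues of $B_j$ lie within $O(\varkappa)$ of $\{0,1\}$, so $\tr B_j=n-4+O(\varkappa)$. For $X=\sum\psi_jX_j$ we conclude that
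\[
 \Div X=4+O(\varkappa),\qquad\nabla_XX=X+O(\varkappa).
\]
Hence $\Div(|X|^{-4}X)=|X|^{-4}\big(\Div X-4|X|^{-2}\langle\nabla_XX,X\rangle\big)=O(\varkappa)$. The other three claims follow because $\varkappa\le C\ep$.
\end{proof}

\begin{proposition}\label{prop:pack}
There are constants $\theta,\ep_2\in(0,1)$ and $\Lambda,C_2\ge1$, depending only on $n$ and $Y$, with the following property. Let $\cC\subset B(p,s)$, and let $s_x\le s$, $x\in\cC$, be numbers with a positive lower bound. Suppose that each $x\in\cC$ is an $(\ep_2,s')$-center for all $s'\in[s_x,s]$, and that all these centers have one type. Put
\[
 \rho(y)\triangleq\inf_{x\in\cC}\Big\{s_x+\theta\,d(x,y)+\Lambda\sqrt{(t(y)-t(x))_+}\Big\},
\]
where the last term is omitted in the cylindrical case.
\begin{enumerate}
\item Every $y$ with $\rho(y)\le r(y)\le s$ is an $\ep_1$-neck point.
\item If $q_i\in\cC$ satisfy $r(q_i)\le\rho(q_i)$, and the balls $B\big(q_i,\frac{\rho(q_i)}{100\Lambda}\big)$ are disjoint, then $\sum_i\rho(q_i)^{n-2}\le C_2s^{n-2}$.
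\end{enumerate}
\end{proposition}

\begin{proof}
Rescale so that $s=1$. The function $\rho$ is $2\Lambda$-Lipschitz. Moreover,
\begin{equation}\label{eq:rho}
 \rho(y')\le\rho(y)+\theta\,d(y,y'),
\end{equation}
provided in the conical case that $t(y')\le t(y)$. Put $A_0=100C_0$, $A_1=2L^2A_0$ and $A=100L^2A_1$. We first choose $\theta$ small, then $\ep'\le\ep_1$ small, and finally $\Lambda$ large and $\ep_2$ small.

\emph{Step 1: the neck region.} Let $\Omega=\{\rho\le Ar,\ r\le A\}$. For $y\in\Omega$, choose $x\in\cC$ for which the expression defining $\rho(y)$ is at most $2Ar(y)$. Then $x$ is a center at the scale $s'=\min\{1,2Ar(y)\}$, and
\[
 r(y)\ge\frac{s'}{2A},\qquad d(x,y)\le\frac{2A^2}{\theta}s' .
\]
In the conical case we also have $t(y)-t(x)\le(2A^2s'/\Lambda)^2$. By Lemma \ref{lem:center}, $\Omega$ consists of $\ep'$-neck points of the given type. This proves (1).

Define subsets of $\Omega$ by
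\[
 U=\{A_0\rho\le r\le A_0\},\qquad G=\{\rho/A_1\le r<A_0\rho,\ r\le A_0\},\qquad O=\Omega\cap\{r\ge1\}.
\]
We think of $G$ and $O$ as the inner and outer boundaries of $U$. Since $\Omega\subset B(p,1+2A^2/\theta)$, we have $m(O)\le C(\theta)$. By \eqref{eq:rho}, $U^L\setminus U\subset G\cup O$. So Proposition \ref{prop:sum} gives
\begin{equation}\label{eq:error}
 \int_Ue^*\,dm\le C\ep'\big(m(G)+m(O)\big).
\end{equation}

\emph{Step 2: the flux bounds the inner boundary.} In the conical case, apply Lemma \ref{lem:field} on each slice of $\Omega$, and put $\beta=|X|$ and $\tilde\rho=\rho$. Then $|\nabla\tilde\rho|\le\theta$. In the cylindrical case put $\beta=R^{-1/2}$, and let $\tilde\rho$ be a smoothing of $\rho$ by a space-time partition of unity at scale $c\,r$. Then $|\partial_t\tilde\rho|\le C\theta/r$. In both cases $r/2<\beta<2r$ and $|\tilde\rho-\rho|\le\theta r$.

Let $\chi$ be the continuous function that vanishes up to $-\log(4A_1)$, has slope $1$ from there to $\log(4A_0)$, and is constant afterwards. Let $\zeta$ be a cutoff that equals $1$ on $[0,2A_0]$ and $0$ on $[4A_0,\infty)$. Put
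\[
 \varphi=\chi\big(\log(\beta/\tilde\rho)\big)\,\zeta(\beta),\qquad G'=\Omega\cap\Big\{\frac{\tilde\rho}{4A_1}<\beta<4A_0\tilde\rho,\ \ \beta<2A_0\Big\}.
\]
Where $\varphi\ne0$ we have $\rho\le9A_1r$ and $r\le8A_0$. So $\varphi$ extends by zero outside $\Omega$. At these points also $N_{L_0}\subset\Omega$, and hence $e^*\le C\ep'$. For small $\theta$,
\[
 G\subset G',\qquad\{\varphi\ne0\}\subset U\cup G'\cup O .
\]
The derivative of $\varphi$ vanishes almost everywhere outside $G'\cup O$. On $G'$, again for small $\theta$,
\begin{align*}
 \langle\nabla\varphi,|X|^{-4}X\rangle&\ge\beta^{-4}\big(\tfrac12-4A_0\theta\big)\ge c\,r^{-4}&&\text{in the conical case},\\
 -R\,\partial_t\varphi&\ge\beta^{-4}\big(\tfrac14-CA_0\theta\big)\ge c\,r^{-4}&&\text{in the cylindrical case}.
\end{align*}
On $O$ the left sides are bounded in absolute value by $Cr^{-4}$.

In the cylindrical case $\varphi$ vanishes near the final time, because a cylindrical chart extends into the future of its base point. So $\int\!\!\int\partial_t(\varphi R\,d\mu)\,dt=0$, and \eqref{eq:cylflux} gives
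\[
 c\,m(G')\le C\,m(O)+C\ep'm(G')+C\int_Ue^*\,dm .
\]
In the conical case, $\int_M\Div(\varphi|X|^{-4}X)\,d\mu=0$ gives the same inequality on each slice. We absorb the term containing $\ep'$ and replace $G'$ by $G$. In the conical case we then integrate in time. By \eqref{eq:error},
\[
 m(G)\le C\,m(O)+C\ep'm(G).
\]
Since $m(G)$ is finite, we conclude that $m(G)\le C(\theta)$.

\emph{Step 3: counting.} Let $\rho_i=\rho(q_i)\le1$. Choose $x\in\cC$ for which the expression defining $\rho(q_i)$ is at most $2\rho_i$. Apply Lemma \ref{lem:center}(2) at the scale $\min\{1,2\rho_i\}$. It gives $y_i$ with $d(q_i,y_i)\le2C_1\rho_i$ and $\rho_i/2\le r(y_i)\le4\rho_i$, and with $t(y_i)=t(q_i)$ in the conical case. By \eqref{eq:rho}, $|\rho(y_i)-\rho_i|\le\rho_i/2$ if $4C_1\theta\le1$.

By \eqref{eq:lip}, for a small $c=c(\Lambda)$ the ball $B(y_i,c\rho_i)$ lies in $G$. Its $m$-measure is at least $c'\rho_i^{n-2}$. If it contains a point $y$, then $\rho_i$ is comparable to $\rho(y)$ and $d(y,q_i)\le C\rho(y)$. By the disjointness hypothesis and the volume bounds, these balls therefore have bounded overlap. So $\sum\rho_i^{n-2}\le C\,m(G)\le C_2$.
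\end{proof}

\section{Proof of Theorems \ref{thm:global} and \ref{thm:local}}

Let $\cB$ be the set of points of $M\times[-2,0]$ that are not $\ep_1$-neck points.

\begin{proposition}\label{prop:bad}
We have $m(\cB\cap B(p,s))\le Cs^{n-2}$.
\end{proposition}

\begin{proof}
Put $a=\theta^{n-2}/(4C_2)$. Take $\eta$ and $\delta\le\theta$ from Lemma \ref{lem:dich} for $\ep_2$ and $a$. Fix the flow. Let $P(h)$ be the supremum of $s^{2-n}m(S)$ over all balls $B(p,s)$ with $s\le s_0$, and all Borel sets $S\subset\cB\cap B(p,s)$ such that
\[
 \cN_x(\delta^{-1}s^2)\ge-h\qquad\text{for all }x\in S .
\]
It is finite because $r$ has a positive lower bound, and it vanishes for $h<0$. We shall prove that
\begin{equation}\label{eq:induct}
 P(h)\le C\big(1+P(h-\delta)\big).
\end{equation}
A bounded number of iterations then bounds $P(Y)$, which is the assertion.

Let $S$ be as above. For $0<\sigma\le s$, put
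\[
 S_\sigma=\{x\in S:\ r(x)\le\delta\sigma,\ \ \cN_x(\delta\sigma^2)\le-h+\delta\}.
\]
These sets increase with $\sigma$, and the points of $S_\sigma$ are $\delta$-pinched at scale $\sigma$. For every $q$,
\begin{equation}\label{eq:drop}
 m\big((S\setminus S_\sigma)\cap B(q,10\sigma)\big)\le P'\sigma^{n-2},\qquad P'\triangleq C\big(1+P(h-\delta)\big).
\end{equation}
Indeed, the points with $r>\delta\sigma$ are handled by the volume bound. The others are covered by boundedly many balls of radius $\delta\sigma$, and in each of these the definition of $P(h-\delta)$ applies.

Call $\sigma\le s$ a \emph{thin scale} of $x$ if $x\in S_\sigma$ and $x$ is not an $(\ep_2,\sigma)$-center. In that case Lemma \ref{lem:dich} covers $S_\sigma\cap B(x,10\sigma)$ by $a\eta^{2-n}$ balls of radius $\eta\sigma$. Together with \eqref{eq:drop}, this gives
\begin{equation}\label{eq:thin}
 m\big(S\cap B(x,10\sigma)\big)\le\big(P'+aP(h)\big)\sigma^{n-2}.
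\end{equation}

\emph{Points with a thin scale.} For each such $x$, choose a thin scale $\sigma_x$ that exceeds half the supremum of its thin scales. If some $\sigma_x>s/2$, then \eqref{eq:thin} already gives $m(S)\le(P'+\frac12P(h))s^{n-2}$. Otherwise each such $x$ is a center, of constant type, at all scales in $[2\sigma_x,s]$.

Choose disjoint balls $B(x_i,\sigma_i)$, $\sigma_i=\sigma_{x_i}$, whose tenfold enlargements cover these points. Apply Proposition \ref{prop:pack} to the $x_i$ of each type, with $s_{x_i}=2\sigma_i$. Disjointness gives
\[
 r(x_i)\le\theta\sigma_i\le\rho(x_i)\le2\sigma_i .
\]
So $\sum\sigma_i^{n-2}\le2C_2\theta^{2-n}s^{n-2}$. By \eqref{eq:thin} and the choice of $a$, these points contribute at most $\big(CP'+\frac12P(h)\big)s^{n-2}$.

\emph{Points of $S_s$ with no thin scale.} For such $x$, let $s_x$ be the least $\sigma$ with $x\in S_\sigma$. Then $x$ is a center, of constant type, at all scales in $[s_x,s]$. Let $\cC$ be the set of these points of one type, and form $\rho$. Since $\cC\subset\cB$, Proposition \ref{prop:pack}(1) gives $r<\rho$ on $\cC$.

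Choose $q_i\in\cC$ such that the balls $B\big(q_i,\frac{\rho(q_i)}{100\Lambda}\big)$ are disjoint and their fivefold enlargements cover $\cC$. A point $x\in\cC$ in the $i$th enlarged ball has $s_x\ge\rho(x)>\rho(q_i)/2$, so $x\notin S_{\rho(q_i)/2}$. By \eqref{eq:drop} and Proposition \ref{prop:pack}(2), the set $\cC$ contributes at most $C_2P's^{n-2}$.

The remaining set $S\setminus S_s$ is estimated by \eqref{eq:drop}. Altogether $P(h)\le\frac12P(h)+CP'$, which is \eqref{eq:induct}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Rescale so that $s=1$. By Shi's estimates, $\cE\le Cr^{-4}$. So the points of $\cB$ and the points with $r>1$ contribute at most $C$, by Proposition \ref{prop:bad} and the volume bound.

For $a\in[1,2]$, let $U_a$ be the set of $\ep_1$-neck points of $B(p,a)$ with $r\le1$. By \eqref{eq:estar} and Proposition \ref{prop:sum},
\[
 \int_{U_1}\cE\,d\mu\,dt\le C\int_{U_a}e^*\,dm\le C\,m(U_a^L\setminus U_a).
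\]
A point $y\in U_a^L\setminus U_a$ lies in $B(p,2+L)$. It belongs to $\cB$, or it has $r(y)>1$, or it satisfies $a\le d(p,y)<a+L^2r(y)$. The first two kinds of points have total measure at most $C$. Averaging over $a$ and using Theorem \ref{thm:basic}(5), we obtain
\[
 \int_{U_1}\cE\,d\mu\,dt\le C+C\int_{B(p,2+L)}r^{-3}\,d\mu\,dt\le C.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:global}]
After taking a product with a flat torus, we may assume that $n\ge3$. Perelman's monotonicity \cite{Pe} gives $\cN\ge-Y$, where $Y$ depends on $g(0)$ and $T$. The volume is bounded because $R$ is bounded below.

For $T'\in[T/2,T)$, rescale $[0,T']$ to $[-4,0]$. By the lower volume bound for balls, $M\times[-1,0]$ is covered by a number of balls of radius $s_0$ that is bounded independently of $T'$. So Theorem \ref{thm:local} bounds the integral of $\cE$ over $M\times[\frac34T',T']$ independently of $T'$. On $M\times[0,\frac34T]$ the function $\cE$ is bounded. Now let $T'\to T$.
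\end{proof}

\begin{remark}
Let $(M^n,g)$ be a closed Einstein manifold with $|Ric|\le n-1$ whose unit balls all have volume at least $v$. After a fixed rescaling, its Ricci flow satisfies the hypothesis of Theorem \ref{thm:local}, by \cite[\S8]{B1}. Hence $\int_{B_1}\big(|Rm|^2+|\nabla^2Rm|\big)\le C(n,v)$ on every unit ball. The bound for the first term is due to Jiang--Naber \cite{JN}; our proof does not use their result.
\end{remark}

Against the heat kernel, $R^2$ is always integrable. So the next $L^2$ estimate holds with no assumption on the flow.

\begin{corollary}
For a flow as in Theorem \ref{thm:global} there is a constant $C$, depending on the flow, such that
\[
 \tau\int_{t(x)-2\tau}^{t(x)-\tau}\!\int_M|Rm|^2\,d\nu_{x;t}\,dt\le C\qquad\text{for all }x\text{ and }0<\tau\le t(x)/8 .
\]
\end{corollary}

\begin{proof}
We may assume that $n\ge3$ and $t(x)\ge T/2$. Since $\frac d{dt}\int R\,d\nu_{x;t}=2\int|Ric|^2d\nu_{x;t}$, Theorem \ref{thm:basic}(3) gives the bound with $R^2$ in place of $|Rm|^2$. On the time interval in question, the Gaussian estimate of \cite[\S7]{B1} gives $K_x\le C\tau^{-n/2}\exp\big(-d(x,\cdot)^2/C\tau\big)$. Theorems \ref{thm:global} and \ref{thm:local} together give $\int_{B(x,s)}\cE\le Cs^{n-2}$ for every $s$, for the flow restricted to $[0,t(x)]$. Summing over $s=2^j\sqrt\tau$ gives $\int\!\!\int\cE K_x\le C/\tau$.
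\end{proof}

We can also compute the leading term of the distribution of large curvature. It is determined by the concentration of the total scalar curvature at time $T$.

\begin{corollary}
For a flow as in Theorem \ref{thm:global}, the limit
\[
 \Theta\triangleq\lim_{\lambda\to\infty}\ \lim_{t\to T}\int_M(R-\lambda)_+\,d\mu
\]
exists and is finite. The space-time volume of $\{|Rm|>\lambda\}$ is $\big(\frac12\Theta+o(1)\big)\lambda^{-2}$ as $\lambda\to\infty$.
\end{corollary}

\begin{proof}
By Theorem \ref{thm:global}, $F=\Delta R+2|Ric|^2-R^2$ is integrable. Since $\frac d{dt}\int R\,d\mu=\int F\,d\mu$ and $R$ is bounded below, $\int R_+\,d\mu$ is bounded. For $\lambda>0$ and almost every $t$,
\[
 \frac d{dt}\int_M(R-\lambda)_+\,d\mu=\lambda\int_{R>\lambda}R\,d\mu+\int_{R>\lambda}F\,d\mu .
\]
So the inner limit exists, and it is nonincreasing in $\lambda$. Integrating in time, we find that $j(\lambda)=\int\!\!\int_{R>\lambda}R$ satisfies $\lambda j(\lambda)\to\Theta$. Therefore
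\[
 \Vol\{R>\lambda\}=\frac{j(\lambda)}\lambda-\int_\lambda^\infty\frac{j(u)}{u^2}\,du=\frac{\Theta+o(1)}{2\lambda^2}.
\]
For each $\ep>0$, the set where $\big||Rm|^2-R^2\big|>\ep\lambda^2$ has volume $o(\lambda^{-2})$. So $R$ can be replaced by $|Rm|$.
\end{proof}

For $S^2$ times a flat torus, $\Theta$ is $8\pi$ times the volume of the torus, and the whole manifold collapses. We do not know whether such a collapse is the only obstruction to square integrability. If the volume of $(M,g(t))$ stays away from zero, must $Rm$ belong to $L^2(M\times[0,T))$?

\end{document}
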